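\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BigO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bs}{\mathbf{s}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\title[Solution operators and complex closed geodesics]{On solution operators and eigenvalues for non-selfadjoint perturbations of the Laplacian in negative curvature}
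\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $P=-\Delta+sQ$ on a closed real-analytic manifold of negative curvature, where $Q$ is any second-order differential operator with complex analytic coefficients and $s$ is small but fixed. The principal symbol of $P$ defines a complex metric. We show that the complex lengths of its closed geodesics determine a sector of times in which $\exp(-tP)$ is bounded and smoothing, even when the symbol of $tP$ has the wrong sign, and a sector which asymptotically contains the eigenvalues. For all but countably many $s$, both sectors are optimal. We also find the exact exponential rate at which $\|\exp(-tP)\|$ blows up as $t\to0$. Thus a phenomenon known for exactly solvable quadratic operators persists for operators with chaotic classical dynamics, in every dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
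\tableofcontents

\section{Introduction}

\subsection{Background and main results}

When $P$ is an elliptic operator, solvability of
\begin{equation}\label{eq.evolution}
\left\{\begin{array}{l}\partial_tu+Pu=0,\\ u|_{t=0}=u_0\in L^2\end{array}\right.
\end{equation}
is usually decided by the sign of the principal symbol $p$. If $\Re p>0$, G\aa rding's inequality provides a semigroup. If $\Re p$ is negative somewhere, the equation is locally a backward heat equation and is ill-posed \cite{Mi}.

Aleman and Viola \cite{AV} showed that this test can be misleading. For a large class of quadratic operators, including the rotated harmonic oscillator $D_x^2+e^{2i\theta}x^2$, they defined $\exp(-tP)$ by closure from the span of the eigenfunctions and determined all $t\in\C$ for which it is bounded. The range of the symbol governs only small times. Later on, boundedness depends on the eigenvalues, which by \cite{Sj74} are generated by the complex frequencies of the Hamilton flow. An ill-posed equation can therefore have a compact, smoothing solution operator.

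Their proof turns $\exp(-tP)$ into a linear change of variables on a Fock space. Since quadratic operators serve as models for general ones, one would like to know whether the phenomenon survives when there is no normal form, and what then replaces the complex frequencies.

An answer must locate the eigenvalues of a non-selfadjoint operator inside the range of its symbol. For smooth coefficients there is typically nothing to gain: under mild hypotheses, adding a smooth random potential makes the eigenvalues fill that range according to the Weyl law \cite{BMS}. For analytic coefficients the spectrum can be much smaller. It has been computed in dimension two when the classical flow is periodic or has suitable invariant tori \cite{MS}, \cite{HS}, \cite{HSV}.

For chaotic flows, the available results concern non-selfadjoint terms which vanish in the semiclassical limit, as in the damped wave equation. There the spectrum is confined to a band by Birkhoff averages \cite{Le}, \cite{Sj00}, but it need not reach the edge of the band \cite{Sc}, and lower bounds on the number of eigenvalues are scarce. The result closest to ours is due to Anantharaman \cite{An}. She used the Selberg trace formula to show that the edge is approached, along a sequence $h\to0$, for twisted Laplacians on hyperbolic surfaces with a twist of semiclassical size between $h|\log h|$ and $o(1)$.

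Here we treat perturbations of the principal symbol, of fixed size, in any dimension and in variable curvature. Let $(M,g_0)$ be a closed connected real-analytic Riemannian manifold of dimension $n\ge2$ with negative sectional curvature. Let $X$ be its universal cover and $\Gamma$ the deck group. Let $Q$ be a differential operator of order at most two with complex-valued real-analytic coefficients, and put
\[
P=-\Delta+sQ,\qquad s\in\C,\quad |s|<s_0.
\]
Throughout, $s_0>0$ is sufficiently small, depending only on $(M,g_0)$ and $Q$.

We write $z_j$ for the eigenvalues of $P$, repeated according to algebraic multiplicity. The generalized eigenfunctions of $P$, and those of $P^*$, span dense subspaces of $L^2(M)$; see Section \ref{sec.solution}. As in \cite{AV}, we define $\exp(-tP)$ for every $t\in\C$ as the closure of the obvious operator on the first of these subspaces.

The principal symbol $p$ of $P$ is dual to a complex metric $g$. We shall see that the distance function on $X$ and the lengths of closed geodesics continue holomorphically from real metrics to $g$. Call them $d(x,y)$ and $\ell(\gamma)$, where $\gamma\in\Gamma\setminus\{1\}$. Set
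\[
\alpha_-=\inf_\gamma\arg\ell(\gamma),\qquad \alpha_+=\sup_\gamma\arg\ell(\gamma),
\]
and define the cone of lengths and the sector of times
\begin{align*}
\cC&=\{re^{i\alpha}\::\:r\ge0,\ \alpha_-\le\alpha\le\alpha_+\},\\
\cT&=\{t\ne0\::\:2\alpha_+-\pi/2<\arg t<2\alpha_-+\pi/2\}.
\end{align*}
Thus $t\in\cT$ means that $\Re(\ell(\gamma)^2/t)\ge c|\ell(\gamma)|^2$ for some $c>0$ and all $\gamma$.

We have three results. The first is a criterion for boundedness.

\begin{theorem}\label{thm.intro.bounded}
For $t\in\cT$, the operator $\exp(-tP)$ is bounded on $L^2(M)$ and maps $L^2(M)$ continuously into $C^\infty(M)$. These operators form a holomorphic semigroup on $\cT$. Conversely, if $s$ lies outside a countable set $\cN$, then $\exp(-tP)$ is unbounded for every $t\notin\overline{\cT}$.
\end{theorem}

The initial condition in \eqref{eq.evolution} is attained in $L^2$ when $u_0$ is holomorphic and bounded in a certain fixed complex neighborhood of $M$. For every $u_0\in L^2(M)$ it is attained weakly against such functions.

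The second result identifies the smallest sector which asymptotically contains the spectrum. The set $\cN$ is the same as above.

\begin{theorem}\label{thm.intro.spectrum}
There is a constant $A$ such that every eigenvalue of $P$ has a square root within distance $A$ of $\{\bar w:w\in\cC\}$. If $s\notin\cN$, then for both signs and every $\delta>0$,
\begin{equation}\label{eq.count}
\limsup_{R\to\infty}R^{-1/2}\,\#\{j\::\:|z_j|\le R,\ |\arg z_j+2\alpha_\pm|\le\delta\}>0 .
\end{equation}
In particular, $\liminf\arg z_j=-2\alpha_+$ and $\limsup\arg z_j=-2\alpha_-$ for $s\notin\cN$.
\end{theorem}

We do not assume that $\alpha_\pm$ are attained by closed geodesics.

The third result says what remains of the range of the symbol. A wave of frequency $k$ travels at speed $2k$, so high frequencies leave a region of backward diffusion almost at once. The waiting time of \cite{AV} therefore shrinks to a singularity at $t=0$. Its size is given by a complex version of Varadhan's formula \cite{Va}.

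\begin{theorem}\label{thm.intro.short}
If $e^{i\varphi}\in\cT$, then
\[
\lim_{r\to0^+}r\log\|\exp(-re^{i\varphi}P)\|=\beta(\varphi):=\frac14\max_{x,y\in X}\Re\left(-e^{-i\varphi}d(x,y)^2\right).
\]
Moreover, $\beta(\varphi)>0$ if and only if $\Re(e^{i\varphi}p)$ is negative somewhere on $T^*M$.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm.intro.bounded}--\ref{thm.intro.short}]
Theorem \ref{thm.intro.spectrum} combines Corollary \ref{cor.spectrum} and Theorem \ref{thm.edge}. The positive part of Theorem \ref{thm.intro.bounded} is Theorem \ref{thm.semigroup}. If $t\notin\overline\cT$, then $\Re(te^{-2i\alpha_\pm})<0$ for at least one sign. For $s\notin\cN$, \eqref{eq.count} then shows that the eigenvalues $e^{-tz_j}$ of $\exp(-tP)$ are unbounded. Theorem \ref{thm.intro.short} combines Theorem \ref{thm.short} and Proposition \ref{prop.sign}.
\end{proof}

The introduction continues with an example and some comments on the method. Section \ref{sec.geodesics} constructs complex geodesics and compares long segments with closed ones. Section \ref{sec.resolvent} builds the resolvent from them with exponentially small error. Section \ref{sec.solution} deduces the results on solution operators, and Section \ref{sec.edge} proves the lower bound \eqref{eq.count}.

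\subsection{An example}

Let $f$ be real-valued and real-analytic on $M$, let $s>0$, and consider the Schr\"odinger equation with variable viscosity
\begin{equation}\label{eq.example}
\partial_ru=-i\Delta u+s\operatorname{div}(f\nabla u),\qquad r>0.
\end{equation}
Its solution operator is $\exp(-tP)$ with $t=-ir$ and $P=-\operatorname{div}(1+isf)\nabla$. Here $g=g_0/(1+isf)$. The first variation of length and Lemma \ref{lem.closed} give
\[
\ell(\gamma)=L(\gamma)-\frac{is}2\int_\gamma f+\BigO(s^2L(\gamma)),
\]
where $L(\gamma)$ is the length for $g_0$. Let $f_-$ and $f_+$ be the infimum and supremum of the averages of $f$ over closed geodesics. Then $-2\alpha_\pm=sf_\mp+\BigO(s^2)$, whereas $\arg p$ takes all the values of $\arctan(sf)$.

If $f_->0$ and $s$ is small, then \eqref{eq.example} has a smoothing solution operator for all $r>0$. If $f_-<0$, the solution operator is unbounded for all $r>0$ and all but countably many small $s$.

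The first case includes functions which change sign. For instance, take $f=f_1-a$, where $f_1\ge0$ vanishes at exactly one point and $a>0$ is small. Then the numerical range of the generator is unbounded in the wrong direction, and the norm of the solution operator is $e^{(\beta+o(1))/r}$ as $r\to0^+$, with $\beta>0$.

\subsection{The method and its limits}

The usual approach to analytic non-selfadjoint operators is to deform phase space until the range of the symbol is as small as possible. For an Anosov flow, the best weights are related to the subactions of \cite{LT}, which in general are known only to be H\"older continuous. We do not see how to reach the exact sector in this way.

We instead sum a Hadamard parametrix over $\Gamma$, as B\'erard \cite{Ber} did for real metrics. The proof rests on the comparison of two exponents. First, every complex distance lies within $\BigO(|s|)$ of $\cC$, however long the geodesic. Up to the edge of the spectrum, no geodesic can therefore amplify by more than $e^{C|s||\lambda|}$ at frequency $\lambda$. Second, the parametrix has relative error $e^{-c|\lambda|}$, with $c$ independent of $s$ and of the length of the geodesic. For small $s$ the second exponent wins, with enough margin to detect individual closed geodesics in the trace.

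The smallness of $s$ is essential to this comparison. The set $\cN$ arises because the contributions of closed geodesics with equal complex lengths might cancel, and we do not know whether it is needed. We do not decide boundedness on the two boundary rays of $\cT$, nor the distribution of eigenvalues between the two edges.

\section{Complex geodesics}\label{sec.geodesics}

We first continue the geometry of $X$ to the complex domain, with estimates independent of distance, and then compare distances with lengths.

Normalize $g_0$ to have curvature at most $-1$. Write $Q=Q_1+iQ_2$, where $Q_1$ and $Q_2$ have real coefficients, and enlarge the family of operators to
\[
P=-\Delta+s_1Q_1+s_2Q_2,\qquad \bs=(s_1,s_2)\in\C^2,\quad \eps=|\bs|.
\]
The original operator corresponds to $\bs=(s,is)$. The enlarged family is stable under complex conjugation, and for small real $\bs$ the metric $g$ is Riemannian and negatively curved. Every geometric object below is the holomorphic continuation of a classical one. The identities of Riemannian geometry therefore persist, and only the estimates need proof.

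We always write $\exp_x$ for the exponential map of $g_0$. For small $\rho$, the map $(x_0,v)\mapsto\exp_{x_0}(iv)$ identifies $\{|v|<\rho\}\subset TX$ with a $\Gamma$-invariant complex neighborhood $X_\rho$ of $X$. We call $x_0$ the base point of $x=\exp_{x_0}(iv)$ and put $m(x)=|v|$. We write $L=L(x,y)$ for the $g_0$-distance between the base points of $x$ and $y$, and $L(\gamma)$ for the translation length of $\gamma$ for $g_0$. Finally, $\sigma=d^2$.

Unless otherwise stated, the constants $C,c>0$ and the auxiliary parameters $\rho,\eta,\eta_1,A$ do not depend on $\bs$. The upper bound on $\eps$ is chosen last.

\subsection{Segments and closed geodesics}

\begin{lemma}\label{lem.segments}
Let $\rho$ be sufficiently small and $\eps<\rho^2$. Then $\sigma$ continues holomorphically in $(\bs,x,y)$ to $x,y\in X_{2\rho}$, with $|\nabla\sigma|\le C(1+L)$. Where $L\ge1$, the function $d$ is holomorphic, $|d|\asymp L$, and $|\nabla d|\le C$.

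Moreover, any $y\in X_{\rho/4}$ and $x\in X_\rho$ are joined by a path $x_h$, $0\le h\le1$, lying on a complex geodesic. Its affine parameter $u(h)$, normalized by $u(0)=0$ and $u(1)=1$, satisfies
\begin{equation}\label{eq.path}
|u|=h,\quad |u'|\le2,\quad \sigma(x_h,y)=u^2\sigma(x,y),\quad |\partial_hx_h|\le C(1+L),
\end{equation}
and
\begin{equation}\label{eq.escape}
\partial_h\,m(x_h)\ge c(1+L)\quad\text{whenever }m(x_h)\ge\rho/2.
\end{equation}
In particular, the path stays in $X_\rho$.
\end{lemma}

\begin{proof}
Suppose first that $L\ge1$. Take Fermi coordinates $(\xi_1,\xi')$ along the complete $g_0$-geodesic through the base points, so that these become $(0,0)$ and $(L,0)$. Since $M$ is compact, the coordinates extend to a complex neighborhood of the $\xi_1$-axis of fixed width. There $g$ is holomorphic and uniformly bounded, and $g=1+\BigO(\eps+|\xi'|^2)$.

A graph $\xi'=w(\xi_1)$ is an unparametrized geodesic if and only if it solves a holomorphic equation $w''=F(\xi_1,w,w')$. For $\bs=0$ the function $w=0$ is a solution, and the linearization is the Jacobi equation. We look for a path $(a,0)+Z(a)$, $0\le a\le L$, on such a graph, where $Z=(Z_\parallel,Z_\perp)$. The first component is at our disposal, and we impose $\ddot Z_\parallel=Z_\parallel$. Then
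\[
\ddot Z_\perp=(1+\dot Z_\parallel)^2F\Big(a+Z_\parallel,Z_\perp,\frac{\dot Z_\perp}{1+\dot Z_\parallel}\Big)+\frac{Z_\parallel\dot Z_\perp}{1+\dot Z_\parallel}.
\]
Together these equations read
\begin{equation}\label{eq.Z}
\ddot Z=B(a)Z+N(a,Z,\dot Z),\qquad N=\BigO(\eps+|Z|^2+|\dot Z|^2).
\end{equation}
Here $N$ is holomorphic in $(\bs,Z,\dot Z)$, and $B$ is a bounded real symmetric matrix with $B\ge1$, by the curvature assumption.

The maximum principle for $|Z|^2$, followed by interpolation, gives for any $Z$
\[
\|Z\|_{C^1}\le C\big(|Z(0)|+|Z(L)|+\|\ddot Z-BZ\|_\infty\big),
\]
with $C$ independent of $L\ge1$. By the contraction principle, \eqref{eq.Z} has a unique small solution for all boundary values in a fixed ball. It is holomorphic in these values and in $\bs$, and for real data it is the real geodesic segment.

The complex arclength $\Theta(a)$ along the path has $\dot\Theta=1+\BigO(\rho)$. Thus $d=\Theta(L)$ is the required continuation, and $\nabla d$ is bounded by the first variation formula. Continuations obtained from nearby base points agree, because they agree at real points. Putting $u=\Theta(a)/\Theta(L)$ and $h=|u|$ gives \eqref{eq.path}, with $da/dh\asymp L$.

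We turn to \eqref{eq.escape}. Up to $\BigO(\rho^2)$, the boundary values of $Z$ are purely imaginary, of lengths $m(y)$ and $m(x)$. Hence, in $C^1$,
\[
Z=iY+\BigO(\rho^2),\qquad m^2=|Y|^2+\BigO(\rho^3),
\]
where $Y$ is a real solution of $\ddot Y=BY$ with $|Y(0)|<\rho/4$ and $|Y(L)|<\rho$. Where $Y\ne0$ we have $|Y|''\ge|Y|$. After the first point at which $|Y|=\rho/4$, the derivative $|Y|'$ is therefore positive and $(|Y|')^2-|Y|^2$ is nondecreasing. Consequently $(|Y|')^2\ge|Y|^2-\rho^2/16$ there. If $m\ge\rho/2$, then $|Y|\ge2\rho/5$, and so $dm/da\ge c\rho$. This is \eqref{eq.escape}.

For $L\le1$, both $\sigma$ and the affinely parametrized geodesic are real-analytic in all their arguments, which range over a compact set modulo $\Gamma$. They therefore continue holomorphically. Take $u=h$. Again $m^2=|Y|^2+\BigO(\rho^3)$ in $C^1$, where now $Y$ is a Jacobi field on $[0,1]$. The function $|Y|$ is convex, so $|Y|'\ge 2\rho/5-\rho/4$ wherever $|Y|\ge2\rho/5$.
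\end{proof}

From now on $\rho$ is fixed and $\eps\ll\rho^2$.

\begin{lemma}\label{lem.closed}
For $\gamma\ne1$, the length $\ell(\gamma)$ continues holomorphically to a ball in $\bs$ independent of $\gamma$, and $\ell(\gamma)=L(\gamma)(1+\BigO(\eps))$.

Along the $g_0$-axis of $\gamma$ there is a complex normal vector field $Z_\gamma$, holomorphic in $\bs$ and invariant under the centralizer $\Gamma_\gamma$, with $\|Z_\gamma\|_{C^2}\le C\eps$. The points of the curve $\exp Z_\gamma$ are critical points of $x\mapsto d(x,\gamma x)$ with critical value $\ell(\gamma)$, and $d$ is additive along this curve.
\end{lemma}

\begin{proof}
Solve \eqref{eq.Z} on the whole axis, with $Z_\parallel=0$, in the space of bounded $C^1$ functions. The same contraction argument applies, and uniqueness gives the invariance. Let $\ell(\gamma)$ be the complex arclength of one period. For real $\bs$ the curve is the $g$-axis of $\gamma$, so the last assertions hold for real $\bs$ and hence for all $\bs$.
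\end{proof}

\subsection{Distances and the cone of lengths}

By Lemma \ref{lem.closed}, $\alpha_\pm=\BigO(\eps)$. We measure depth below the upper edge of $\cC$ by
\[
\dep(\tau)=\Re(\omega\tau),\qquad \omega=ie^{-i\alpha_+}.
\]
Thus $\dep(\tau)=|\tau|\sin(\alpha_+-\arg\tau)$, which is nonnegative on $\cC$. The next proposition is an analogue of a familiar fact in ergodic optimization: Birkhoff integrals exceed the maximal average by at most a constant (cf.\ \cite{LT}).

\begin{proposition}\label{prop.cone}
There is a constant $C_0$ with the following properties.
\begin{enumerate}[(i)]
\item For all $x,y\in X$, we have $d=L(1+\BigO(\eps))$ and $\dist(d(x,y),\cC)\le C_0\eps$.
\item There are $\gamma$ with $L(\gamma)$ arbitrarily large and $\dep\ell(\gamma)\le C_0\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
At real points $|\sigma|\le CL^2$, since $\sigma$ vanishes to second order on the diagonal. The Schwarz lemma in $\bs$ gives $d=L(1+\BigO(\eps))$, which proves (i) for bounded $L$. It also gives $|\nabla(d-L)|\le C\eps$ where $L\ge1$.

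We use the specification property of the geodesic flow \cite{Bo}: for each $\delta>0$ there is a constant $C$ such that every orbit segment is $\delta$-shadowed by a closed orbit whose period differs from the length of the segment by at most $C$. Given $x,y\in X$ far apart, we thus find $\gamma$ and a point $x'$ on its axis with $L(x,x')+L(y,\gamma x')\le C$. By the gradient bound and Lemma \ref{lem.closed},
\[
(d-L)(x,y)=(d-L)(x',\gamma x')+\BigO(\eps)=\ell(\gamma)-L(\gamma)+\BigO(\eps).
\]
Since $|L(x,y)-L(\gamma)|\le C$, it follows that
\begin{equation}\label{eq.closing}
d(x,y)=\frac{L(x,y)}{L(\gamma)}\,\ell(\gamma)+\BigO(\eps).
\end{equation}
This proves (i).

For (ii), let $T$ be large. By the definition of $\alpha_+$, some $\gamma$ has $\dep\ell(\gamma)\le\eps L(\gamma)/T$. Replacing $\gamma$ by a power, we may assume that $L(\gamma)\ge T$. Cut one period of its axis into $J$ segments with lengths in $[T,2T]$ and endpoints $x_0,\dots,x_J$. By Lemma \ref{lem.closed},
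\[
\sum_{j=1}^J\dep d(x_{j-1},x_j)=\dep\ell(\gamma)+\BigO(J\eps)\le CJ\eps .
\]
One of the segments therefore has $\dep d\le C\eps$, with $C$ independent of $T$. Apply \eqref{eq.closing} to that segment.
\end{proof}

\section{The resolvent up to the edge of the spectrum}\label{sec.resolvent}

In this section we estimate the Hadamard coefficients at all distances, sum them to a parametrix on $X$, and pass to the quotient.

\subsection{The Hadamard coefficients}

Write $P=-\Delta_g+V+V_0$, with $V$ a vector field and $V_0$ a function. All operators act in the variable $x$. Put $b=\frac14(\Delta_g\sigma-V\sigma)-\frac n2$. Hadamard's transport equations (cf.\ \cite[Sec.~17.4]{Ho}) are
\begin{equation}\label{eq.transport}
\left(k+b+\tfrac12\nabla^g\sigma\cdot\nabla\right)U_k=-PU_{k-1},\qquad U_{-1}=0,\quad U_0(y,y)=1.
\end{equation}
Their solutions are integrals along the geodesic from $y$ to $x$:
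\begin{equation}\label{eq.U}
U_0=\exp\Big(-\int b\,\frac{du}u\Big),\qquad U_{k+1}=-U_0\int u^k\,\frac{PU_k}{U_0}\,du .
\end{equation}
The paths of Lemma \ref{lem.segments} stay in $X_\rho$ and, before reparametrization, depend holomorphically on $(\bs,x,y)$. By induction, \eqref{eq.U} continues each $U_k$ holomorphically to $X_\rho\times X_{\rho/4}$.

\begin{proposition}\label{prop.Hadamard}
On $X_{\rho/2}\times X_{\rho/4}$ we have
\[
|U_k|\le C^{k+1}k!\,(1+L)^{-k}e^{CL},\qquad k\ge0.
\]
\end{proposition}

\begin{remark*}
The factor $(1+L)^{-k}$ is what makes the accuracy of the parametrix independent of $L$. It comes from \eqref{eq.escape}, which keeps all but a bounded part of the geodesic away from the boundary of $X_\rho$.
\end{remark*}

\begin{proof}
We use weighted norms of Nagumo type. Fix $y$, and define on $X_\rho$
\[
q=1+(1+|\sigma|)^{1/2},\qquad v=(2m/\rho-1)_+,\qquad \theta=1-v^2.
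\]
The functions $q$ and $v$ are uniformly Lipschitz, and $q\asymp1+L$. A subscript $h$ denotes evaluation at $x_h$, and no subscript denotes evaluation at $x$.

We have $|b|\le C(1+L)$ and $b(y,y)=0$, so $|b_h|\le Cqh$ by \eqref{eq.path}. Hence
\[
|U_0(x)/U_0(x_h)|\le e^{C_1q(1-h)}
\]
for some $C_1$. Set
\[
w_k=e^{(C_1+1)q}(q\theta)^{-k},\qquad N_k=\sup_{X_\rho}|U_k|/w_k .
\]
Then $N_0\le1$, and it suffices to prove that $N_{k+1}\le C(k+1)N_k$.

Write $K=k+1$. Consider the ball about a point of $X_\rho$ of radius
\[
c\min\big\{(\theta/K)^{1/2},\ \theta/(Kv),\ q/K\big\}.
\]
On it $\theta$ and $q$ change by factors $1+\BigO(c/K)$, and $q$ changes by $\BigO(1)$. For small $c$ the ball thus lies in $X_\rho$, and $w_k$ changes on it by a bounded factor. Since $1/\theta=1+v^2/\theta$, Cauchy's inequalities give
\[
|PU_k|\le CN_kw_k\Big(K+\frac{K^2v^2}{\theta^2}+\frac{K^2}{q^2}\Big).
\]

Along the path, $q_h=1+(1+h^2|\sigma|)^{1/2}$, so $q-q_h\ge q(1-h)-3$. The function $\kappa=hq/q_h$ increases from $0$ to $1$, because
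\[
\kappa'=\frac q{q_h^2}\Big(1+\frac1{q_h-1}\Big)\ge\frac q{q_h^2}.
\]
Inserting these estimates in \eqref{eq.U}, we obtain
\[
|U_{k+1}|\le CN_ke^{(C_1+1)q}q^{-k}\int_0^1\frac{\kappa^k}{\theta_h^k}\Big(K+\frac{K^2v_h^2}{\theta_h^2}+\frac{K^2}{q_h^2}\Big)e^{-q(1-h)}\,dh .
\]
By \eqref{eq.escape}, we have $\theta_h\ge\theta$, and $\partial_hv_h\ge cq$ where $v_h>0$. The three terms of the integral are therefore bounded, in order, by
\[
\frac{K}{q\theta^k},\qquad \frac{CK^2}q\int_0^v\frac{v'\,dv'}{(1-v'^2)^{k+2}}\le\frac{CK}{q\theta^{k+1}},\qquad \frac{K^2}{q\theta^k}\int_0^1\kappa^k\,d\kappa=\frac K{q\theta^k}.
\]
Thus $|U_{k+1}|\le CKN_kw_{k+1}$.
\end{proof}

\subsection{A parametrix on the universal cover}

With $\nu=k+1-n/2$, let
\[
F_k=\frac2{(4\pi)^{n/2}}\Big(\frac d{2\lambda}\Big)^\nu K_\nu(\lambda d),\qquad
G_k=\frac{2\sqrt\pi}{(4\pi)^{n/2}}\,\frac{(\tau^2-\sigma)^{\nu-1/2}}{4^\nu\,\Gamma(\nu+1/2)} .
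\]
The standard integral representations of the Bessel function $K_\nu$ give, for $\lambda>0$ and $\Re\sigma>0$,
\begin{equation}\label{eq.F}
F_k=\int_0^\infty(4\pi t)^{-n/2}t^ke^{-\lambda^2t-\sigma/4t}\,dt=\int_d^\infty e^{-\lambda\tau}G_k\,d\tau .
\end{equation}
The last expression requires $\nu>-1/2$, and we use $G_k$ only for $k\ge n+1$. Direct differentiation, using $g(\nabla^g\sigma,\nabla^g\sigma)=4\sigma$ and \eqref{eq.transport}, shows that
\begin{equation}\label{eq.telescope}
(\partial_\tau^2+P)(U_kG_k)=(PU_k)G_k-(PU_{k-1})G_{k-1}.
\end{equation}

Call a pair $(x,y)\in X_{\rho/4}\times X_{\rho/4}$ \emph{admissible} if $\sigma\neq0$ and $|\arg\sigma|<1/100$. Distinct real points form an admissible pair. By Proposition \ref{prop.Hadamard}, the series
\[
W=\sum_{k\ge n+2}U_kG_k
\]
converges for $|w|\le c(1+L)$, where $w=\tau^2-\sigma$. It equals $w^{(n+5)/2}$ times a holomorphic function of $(w,x,y)$ bounded by $Ce^{CL}$. Fix $c_0>0$ so small that
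\[
w_1=c_0e^{-i\pi/3}(1+\sigma)^{1/2}
\]
lies within half this radius, and put $\tau_1=(\sigma+w_1)^{1/2}$. For admissible pairs and for $\lambda$ in
\[
\Sigma=\{|\lambda|\ge1,\ -\pi/12\le\arg\lambda\le7\pi/12\},
\]
we define
\begin{equation}\label{eq.E}
E(\lambda;x,y)=\sum_{k=0}^{n+1}U_kF_k+\int_d^{\tau_1}e^{-\lambda\tau}W\,d\tau .
\end{equation}
The path of integration is $\tau=(\sigma+w)^{1/2}$ with $w\in[0,w_1]$. The function $E$ is $\Gamma$-invariant and holomorphic in $(\lambda,\bs,x,y)$. Integral kernels are always taken with respect to the complex density $dV=\sqrt{\det g}\,dy$.

\begin{lemma}\label{lem.parametrix}
For admissible pairs and $\lambda\in\Sigma$,
\begin{equation}\label{eq.E.bound}
|E|\le C|\lambda|^n|d|^{1-n}e^{C|d|}\,|e^{-\lambda d}|.
\end{equation}
Where $|d|$ is bounded below,
\begin{equation}\label{eq.E.leading}
e^{\lambda d}E=\lambda^{(n-3)/2}\Big(\tfrac12(2\pi d)^{(1-n)/2}U_0+\BigO(e^{C|d|}/|\lambda|)\Big).
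\end{equation}
On $X\times X$, the distribution $(P+\lambda^2)E$ is the kernel of the identity plus a continuous function $K$, holomorphic in $\lambda$, with
\begin{equation}\label{eq.K}
|K|\le Ce^{-c|\lambda|+CL}\,|e^{-\lambda d}|.
\end{equation}
\end{lemma}

\begin{proof}
As $w$ runs along the ray through $w_1$, the argument of $\tau-d=w/(\tau+d)$ stays within $1/100$ of $[-\pi/3,-\pi/6]$. Also $|w_1|\asymp|\tau_1+d|\asymp1+L$. Hence
\begin{equation}\label{eq.descent}
\Re\lambda(\tau-d)\ge c|\lambda||\tau-d|,\qquad |\tau_1-d|\asymp1 .
\end{equation}
Now \eqref{eq.E.bound} and \eqref{eq.E.leading} follow from the bound on $W$ and the behavior of $K_\nu$ at zero and at infinity.

Applying $P+\lambda^2$ to the finite sum in \eqref{eq.E} gives the identity plus $(PU_{n+1})F_{n+1}$. Indeed, for $\lambda>0$ this is the Laplace transform of the usual identity for the heat parametrix. That parametrix tends to the identity as $t\to0$, because $\Re\sigma\ge cL^2$ and
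\[
(4\pi t)^{-n/2}\int_{\R^n} e^{-g(v,v)/4t}\sqrt{\det g}\,dv=1.
\]
The other values of $\lambda$ follow by analytic continuation.

The integral in \eqref{eq.E} is $C^2$ on $X\times X$, including the diagonal. To see this, use $w$ as the variable of integration and note that $|\sigma+w|\ge c|w|$. By \eqref{eq.telescope}, we have $(\partial_\tau^2+P)W=-(PU_{n+1})G_{n+1}$. Apply $P+\lambda^2$ to the integral and integrate by parts twice in $\tau$. The endpoint $\tau=d$ contributes nothing, so by \eqref{eq.F},
\[
K=(PU_{n+1})\int_{\tau_1}^\infty e^{-\lambda\tau}G_{n+1}\,d\tau+\BigO\big(|\lambda|e^{CL}|e^{-\lambda\tau_1}|\big).
\]
Here the path continues along the same ray in $w$, and the error consists of the boundary terms at $\tau_1$, which are continuous. Then \eqref{eq.descent} gives \eqref{eq.K}.
\end{proof}

\subsection{Passing to the quotient}

Let $\cC^*=\{\lambda:\Re(\lambda w)\ge0\text{ for all }w\in\cC\}$, and for large $A>0$ put
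\[
\Lambda=A+\cC^* .
\]
The upper boundary of $\Lambda$ is the half-line $A+\omega\R_+$. By Proposition \ref{prop.cone},
\begin{equation}\label{eq.amplify}
|e^{-\lambda d(x,y)}|\le Ce^{-AL/2+C_0\eps|\lambda|},\qquad \lambda\in\Lambda,\quad x,y\in X.
\end{equation}

\begin{theorem}\label{thm.resolvent}
If $A$ is large and $\eps$ is small, then $R(\lambda)=(P+\lambda^2)^{-1}$ exists for all $\lambda\in\Lambda$, and
\begin{equation}\label{eq.R}
\|R(\lambda)\|\le C|\lambda|^ne^{C_0\eps|\lambda|}.
\end{equation}
The exponential factor can be omitted when $|\arg(\lambda-A)|\le2\pi/5$. For $\lambda\in\Lambda\cap\Sigma$, the kernel of $R(\lambda)$ is
\begin{equation}\label{eq.kernel}
\sum_{\gamma\in\Gamma}E(\lambda;x,\gamma y)+\BigO(e^{-c|\lambda|}),
\end{equation}
where the remainder is continuous on $M\times M$ and holomorphic in $\lambda$.
\end{theorem}

\begin{proof}
By complex conjugation it suffices to treat $\lambda\in\Lambda\cap\Sigma$. The orbits of $\Gamma$ grow at most exponentially. For large $A$, \eqref{eq.amplify} therefore allows us to sum $E$ and $K$ over $\Gamma$. We obtain operators on $L^2(M)$ with
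\[
(P+\lambda^2)\mathbf E=1+\mathbf K.
\]
The kernel of $\mathbf E$ has integral at most $C|\lambda|^ne^{C_0\eps|\lambda|}$ in absolute value, in each variable separately. If $|\arg(\lambda-A)|\le2\pi/5$, then $\Re(\lambda-A)d\ge0$ and the exponential factor is absent. The kernel of $\mathbf K$ is continuous and bounded by $Ce^{-(c-C_0\eps)|\lambda|}$.

Take $C_0\eps<c/4$. Since $|\lambda|\ge A/2$, we may assume that $\|\mathbf K\|\le1/2$. Then $P+\lambda^2:H^2\to L^2$ is surjective. It has index zero, so it is invertible, and
\[
R=\mathbf E-\mathbf E\big(\mathbf K-\mathbf K(1+\mathbf K)^{-1}\mathbf K\big).
\]
The last term has a continuous kernel bounded by $C|\lambda|^ne^{-c|\lambda|/2}$.
\end{proof}

\begin{corollary}\label{cor.spectrum}
Every eigenvalue of $P$ has a square root within distance $A$ of $\{\bar w:w\in\cC\}$.
\end{corollary}

\begin{proof}
If $k^2$ is an eigenvalue, neither $ik$ nor $-ik$ lies in $\Lambda$. On $[\alpha_-,\alpha_+]$, the function $\Im(ke^{i\alpha})$ therefore takes a value greater than $-A$ and a value less than $A$. So $|\Im(ke^{i\alpha})|\le A$ for some $\alpha$ in this interval.
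\end{proof}

\section{Solution operators and their short-time behavior}\label{sec.solution}

We first justify the definition of $\exp(-tP)$. The Keldysh--Lidskii theorem \cite[Ch.~V, Sec.~6]{GK} states that an operator in the Schatten class $\mathfrak S_n$ has complete generalized eigenvectors if its numerical range lies in a sector with vertex $0$ and opening at most $\pi/n$. This applies to $(P+1)^{-1}$ and its adjoint, because the numerical range of $P+1$ lies in $\{|\arg z|\le C\eps\}$. Hence $\exp(-tP)$, defined on the span of the generalized eigenfunctions, is densely defined. It has a densely defined adjoint, so it is closable.

\subsection{Construction of the semigroup}

The connection between resolvent bounds like \eqref{eq.R} and semigroups which are singular at $t=0$ is classical; see for instance \cite{Be}.

\begin{theorem}\label{thm.semigroup}
For $t\in\cT$,
\begin{equation}\label{eq.S}
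\exp(-tP)=\frac1{2\pi i}\int_{\partial\Lambda}e^{t\lambda^2}R(\lambda)\,2\lambda\,d\lambda,
\end{equation}
with $\partial\Lambda$ oriented upwards. This is a holomorphic semigroup of continuous maps from $L^2(M)$ to $C^\infty(M)$, and $(\partial_t+P)\exp(-tP)=0$.

Let $f$ be holomorphic and bounded on $\Gamma\backslash X_\rho$, and let $t\to0$ along a ray in $\cT$. Then $\exp(-tP)f\to f$ in $L^2$, and $\langle\exp(-tP)u,f\rangle\to\langle u,f\rangle$ for every $u\in L^2(M)$.
\end{theorem}

\begin{proof}
The two rays of $\partial\Lambda$ have directions $\pm ie^{-i\alpha_\pm}$. The condition $t\in\cT$ says exactly that $e^{t\lambda^2}$ has Gaussian decay along both. By \eqref{eq.R}, the integral converges in norm and is holomorphic in $t$. Since $PR=1-\lambda^2R$, applying $P^k$ multiplies the integrand by $(-\lambda^2)^k$. This gives the differential equation and, by elliptic regularity, the smoothing property.

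In the variable $\zeta=\lambda^2$, the contour has all the points $-z_j$ on its left. The residue theorem therefore proves \eqref{eq.S} on generalized eigenfunctions. Both \eqref{eq.S} and the semigroup law follow by density.

For $f$ as in the statement, Cauchy's inequalities give $\|P^kf\|\le C_f(C_2k)^{2k}$, with $C_2$ independent of $f$ and $\bs$. Use the identity
\[
Rf=\sum_{k<N}\frac{(-P)^kf}{\lambda^{2k+2}}+\frac{R(-P)^Nf}{\lambda^{2N}},\qquad N=\Big\lfloor\frac{|\lambda|}{eC_2}\Big\rfloor .
\]
The last term is $\BigO(e^{-2N}\|R\|)$, which is exponentially small when $\eps$ is small. Thus $Rf=\lambda^{-2}f+\BigO(|\lambda|^{-4})$ on $\Lambda$. The first term contributes $f$ to \eqref{eq.S}. The contribution of the second tends to zero, by dominated convergence and Cauchy's theorem in $\Lambda$. The last assertion follows by applying this to $P^*$.
\end{proof}

\subsection{The exact rate of blow-up}

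In this subsection the constants may depend on $\bs$ and $\varphi$. Let $e^{i\varphi}\in\cT$. By Proposition \ref{prop.cone}, $\Re(e^{-i\varphi}\sigma)\to+\infty$ as $L\to\infty$. The maximum defining $\beta(\varphi)$ is therefore attained. Taking $x=y$ shows that $\beta(\varphi)\ge0$.

\begin{theorem}\label{thm.short}
With $t=re^{i\varphi}$, we have $r\log\|\exp(-tP)\|\to\beta(\varphi)$ as $r\to0^+$.
\end{theorem}

\begin{proof}
By complex conjugation we may assume that $\varphi\le0$. Rotate the lower ray in \eqref{eq.S} about $A$ until its direction has argument $-3\pi/8-\varphi/2$. The Gaussian decay persists, and on the new ray the resolvent is polynomially bounded. This ray therefore contributes $\BigO(r^{-C})$ in norm. On the upper ray we insert \eqref{eq.kernel}. Up to an operator of norm $\BigO(r^{-C})$, the kernel of $\exp(-tP)$ is then $\sum_\gamma H(x,\gamma y)$, where
\[
H(x,y)=\frac1{2\pi i}\int_{A+\omega\R_+}e^{t\lambda^2}E(\lambda;x,y)\,2\lambda\,d\lambda .
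\]
For each pair $(x,y)$ separately, we may now move the contour within $\Sigma$.

Choose $\delta>0$ so small that the Gaussian decay persists when $\omega$ is rotated to $\omega e^{-i\delta}$. By Proposition \ref{prop.cone}, there is $L_0$ such that $\Re(\omega e^{-i\delta}d)\ge0$ for $L\ge L_0$. For these pairs, the rotation and \eqref{eq.E.bound} give $|H|\le Cr^{-C}e^{-(A/2-C')L}$, with $C'$ independent of $\bs$ and $\varphi$. As in Theorem \ref{thm.resolvent}, this can be summed over $\Gamma$, and the sum is $\BigO(r^{-C})$.

For $L\le L_0$, write
\[
t\lambda^2-\lambda d=t(\lambda-\lambda_*)^2-\frac\sigma{4t},\qquad \lambda_*=\frac d{2t}.
\]
The argument of $\lambda_*$ is within $\BigO(\eps)$ of $[0,\pi/2]$. Replace the contour by the segment from $A$ to $A+\lambda_*$, followed by the half-line in the direction $\omega$. On $[0,\lambda_*]$ the real part of the exponent lies between $0$ and $-\Re(\sigma/4t)$, and on the half-line it decreases quadratically. The shift by $A$ changes the exponent by $\BigO(1+r|\lambda|)$. Therefore
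\[
|H|\le Cr^{-C}L^{1-n}\max\{1,|e^{-\sigma/4t}|\},
\]
and Schur's test gives $\|\exp(-tP)\|\le Cr^{-C}e^{\beta/r}$.

If $\beta=0$, the matching lower bound is $\|\exp(-tP)\|\ge|e^{-tz_1}|$. So suppose that $\beta>0$, and consider a pair with $\Re(\sigma/t)<0$. Then $\varphi$ is within $\BigO(\eps)$ of $-\pi/2$. The directions of $\lambda_*$ and $\omega$ are thus close to each other, and both are directions of descent from the saddle point. The contour consequently crosses from one valley to the other. The saddle point method and \eqref{eq.E.leading} give, locally uniformly,
\begin{equation}\label{eq.saddle}
H=(4\pi t)^{-n/2}e^{-\sigma/4t}(U_0+o(1)).
\end{equation}

It remains to exclude cancellation in the sum over $\Gamma$. For $\gamma\ne\gamma'$, the analytic function $\sigma(x,\gamma y)-\sigma(x,\gamma'y)$ is not constant, since it takes opposite nonzero values at $x=\gamma y$ and $x=\gamma'y$. Hence there is a dense set of pairs $(x_0,y_0)$ at which the differentials of the functions $\sigma(x,\gamma y)$ are pairwise distinct. Choose such a pair for which
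\[
\beta'=\tfrac14\max_\gamma\Re\big(-e^{-i\varphi}\sigma(x_0,\gamma y_0)\big)
\]
is positive and as close to $\beta$ as we wish.

In local coordinates put $x=x_0+ru$ and $y=y_0+rv$, with $|u|,|v|\le1$. By \eqref{eq.saddle},
\[
\sum_\gamma H(x,\gamma y)=r^{-n/2}e^{\beta'/r}\Big({\sum_\gamma}'c_\gamma(r)\,e^{l_\gamma(u,v)}+o(1)\Big).
\]
The last sum runs over the finitely many maximizing $\gamma$. The $l_\gamma$ are distinct linear forms, and $|c_\gamma(r)|$ is positive and independent of $r$. The functions $e^{l_\gamma}$ are linearly independent, so the integral operator on the unit ball with kernel $\sum'c_\gamma(r)e^{l_\gamma}$ has norm bounded below. Thus $\|\exp(-tP)\|\ge cr^{n/2}e^{\beta'/r}$ for small $r$.
\end{proof}

\begin{proposition}\label{prop.sign}
We have $\beta(\varphi)=0$ if and only if $\Re(e^{i\varphi}p)\ge0$ on $T^*M$.
\end{proposition}

\begin{proof}
For an invertible complex symmetric matrix $G$, we have $\Re(G^{-1})=G^{-1}(\Re G)(G^{-1})^*$. So if $\Re(e^{i\varphi}p)$ takes a negative value, then so does $\Re(e^{-i\varphi}g)$. Near the diagonal $\sigma=g(x-y,x-y)+\BigO(|x-y|^3)$, and hence $\beta(\varphi)>0$.

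Conversely, suppose that $\Re(e^{i\varphi}p)\ge0$, and let $\varphi'=a\varphi$ with $0\le a<1$. Then $\Re(e^{i\varphi'}p)$ is positive definite. By G\aa rding's inequality, $\exp(-re^{i\varphi'}P)$ stays bounded as $r\to0$. Theorem \ref{thm.short} gives $\Re(e^{-i\varphi'}\sigma)\ge0$ everywhere, and we let $a\to1$.
\end{proof}

\section{Eigenvalues along the edges}\label{sec.edge}

We finally take the trace in \eqref{eq.kernel} and show that a closed geodesic near an edge of $\cC$ forces eigenvalues near the corresponding edge of the spectrum. The scheme is that of the trace formulas of Selberg and of Duistermaat and Guillemin \cite{DG}. The exponentially small remainder is needed because the lengths may all lie strictly inside $\cC$. By complex conjugation it suffices to treat $\alpha_+$. We return to $\bs=(s,is)$.

\subsection{A trace formula}

We write $[\gamma]$ for the nontrivial conjugacy classes of $\Gamma$. Their number grows at most exponentially in $L(\gamma)$, and we take $A$ large enough for the sums below to converge.

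\begin{lemma}\label{lem.orbital}
There are $\eta_1>0$ and functions $b_\gamma(\lambda)$, holomorphic in $\Sigma'=\{|\lambda|>1,\ |\arg\lambda-\pi/2|<3\eta_1\}$, such that for $\lambda\in\Lambda\cap\Sigma'$,
\[
\int_M\sum_{\gamma\ne1}E(\lambda;x,\gamma x)\,dV=\sum_{[\gamma]}e^{-\lambda\ell(\gamma)}b_\gamma(\lambda)+\BigO(e^{-c|\lambda|}).
\]
They satisfy $|b_\gamma|\le C|\lambda|^ne^{CL(\gamma)}$. As $\lambda\to\infty$ we have $\lambda b_\gamma(\lambda)\to a_\gamma(s)$, where $a_\gamma$ is holomorphic for $|s|<s_0$ and $a_\gamma(0)>0$.
\end{lemma}

\begin{proof}
Unfolding, the left-hand side is the sum over $[\gamma]$ of
\[
I_\gamma=\int_{\Gamma_\gamma\backslash X}E(\lambda;x,\gamma x)\,dV .
\]
Put $\psi(x)=d(x,\gamma x)$, let $\psi_0$ be this function for $s=0$, and let $r(x)$ be the distance from $x$ to the axis of $\gamma$. Since $L(\gamma)$ is bounded below, Lemma \ref{lem.segments} bounds the derivatives of $\psi$ in a fixed complex neighborhood of $X$, uniformly in $\gamma$.

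The function $\psi_0$ is convex and equals $L(\gamma)$ on the axis. Its Hessian in a normal direction $v$ is the index form of a Jacobi field $J$ with $J(0)=v$. This is at least $\int_0^{L(\gamma)}(|J'|^2+|J|^2)\ge c|v|^2$. Consequently, uniformly in $\gamma$,
\begin{equation}\label{eq.convex}
\psi_0-L(\gamma)\asymp\min\{r^2,r\},\qquad |\nabla\psi_0|\asymp\min\{r,1\}.
\end{equation}

Extend $Z_\gamma$ from the axis by parallel transport along normal geodesics, and multiply it by a cutoff function of $r$ which equals $1$ near $0$ and vanishes for $r\ge1$. For a small fixed $\eta>0$, deform the domain of integration to
\[
\tilde x=\exp_x\big(Z_\gamma(x)-i\eta\nabla\psi_0(x)\big),
\]
by scaling the vector field from $0$ to $1$. During the deformation the pairs $(\tilde x,\gamma\tilde x)$ are admissible and the Jacobian is bounded. For fixed $\lambda\in\Lambda$ the integrand is $\BigO(e^{-(A/2-C)\psi_0})$, so by Stokes' theorem $I_\gamma$ is unchanged.

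Where $r\ge1$, Taylor's formula gives
\[
\psi(\tilde x)=\psi(x)-i\eta|\nabla\psi_0|^2+\BigO(\eta^2+\eps).
\]
For $\eps\ll\eta\ll1$ and $\lambda\in\Lambda\cap\Sigma'$, \eqref{eq.amplify} and \eqref{eq.convex} yield $|e^{-\lambda\psi(\tilde x)}|\le Ce^{-A\psi_0/2-c\eta|\lambda|}$. These parts of the integrals therefore add up to $\BigO(e^{-c|\lambda|})$.

Where $r\le1$, put $\Phi(x)=\psi(\tilde x)-\ell(\gamma)$. By Lemma \ref{lem.closed}, $\Phi$ vanishes to second order on the axis for every $s$, so $|\Phi|\le Cr^2$. Taylor's formula at $s=0$ and the Schwarz lemma in $s$ give
\[
\Phi=\psi_0-L(\gamma)-i\eta|\nabla\psi_0|^2+\BigO\big((\eta^2+\eps)r^2\big).
\]
If $\eta_1\ll\eta$, it follows that $\Re(\lambda\Phi)\ge c|\lambda|r^2$ for $0\le\arg\lambda\le\pi/2+3\eta_1$. For these $\lambda$ we define
\[
b_\gamma(\lambda)=\int_{r\le1}e^{-\lambda\Phi}\,(e^{\lambda d}E)(\lambda;\tilde x,\gamma\tilde x)\,dV(\tilde x).
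\]
The bound on $b_\gamma$ follows from \eqref{eq.E.bound}. Laplace's method in the $n-1$ normal variables and \eqref{eq.E.leading} show that $\lambda b_\gamma$ has a limit $a_\gamma(s)$. The convergence is uniform in $\arg\lambda$ and locally uniform in $s$, so $a_\gamma$ is holomorphic.

For $s=0$ we compute the limit along $\lambda\to+\infty$. By \eqref{eq.convex} the region $r\ge1$ is then negligible, so $a_\gamma(0)=\lim\lambda e^{\lambda L(\gamma)}I_\gamma$. Laplace's method on the undeformed domain shows that this is positive, because $U_0>0$.
\end{proof}

We now define the exceptional set. Let $\cN$ be the set of $s$ at which $\sum_{[\gamma]\in S}a_\gamma(s)=0$ for some finite nonempty set $S$ of classes. Each such sum is holomorphic and positive at $s=0$, so $\cN$ is countable.

Let $D=-(2\lambda)^{-1}\partial_\lambda$. The operator $R^n=D^{n-1}R/(n-1)!$ is of trace class and has a continuous kernel. By Lidskii's theorem, the integral of this kernel over the diagonal is $\sum_j(z_j+\lambda^2)^{-n}$. We compute it from \eqref{eq.kernel}.

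For the term $\gamma=1$, note that $D^{n-1}F_k=F_{k+n-1}$, which on the diagonal is a constant times a power of $\lambda$. The integral in \eqref{eq.E} is holomorphic and bounded in $\Sigma$ on the diagonal. For the other terms we differentiate Lemma \ref{lem.orbital}, using Cauchy's inequalities for the remainders. On the half-line $A+1+\omega\R_+$, for large $|\lambda|$, we obtain
\begin{equation}\label{eq.trace}
\lambda^n\sum_j(z_j+\lambda^2)^{-n}-B_1(\lambda)=\sum_{[\gamma]}e^{-\lambda\ell(\gamma)}B_\gamma(\lambda)+\BigO(e^{-c_1|\lambda|}),
\end{equation}
with $c_1>0$ independent of $s$. The functions $B_1$ and $B_\gamma$ are holomorphic for $|\lambda|>2$ and $|\arg\lambda-\pi/2|<2\eta_1$. There $B_1$ is polynomially bounded, and
\begin{equation}\label{eq.B}
|B_\gamma|\le C|\lambda|^{2n}e^{CL(\gamma)},\qquad \lim_{\lambda\to\infty}B_\gamma=\frac{(\ell(\gamma)/2)^{n-1}}{(n-1)!}\,a_\gamma(s).
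\end{equation}
Our last condition on $\eps$ is $C_0\eps<c_1$.

\subsection{The lower bound}

\begin{theorem}\label{thm.edge}
If $s\notin\cN$, then \eqref{eq.count} holds.
\end{theorem}

\begin{remark*}
We remove a sparse set of eigenvalues with an entire function of minimal type, as in the classical proofs of the Fabry--P\'olya gap theorem.
\end{remark*}

\begin{proof}
Suppose that, for some $\delta>0$, the nonzero eigenvalues with $|\arg z_j+2\alpha_+|\le\delta$ have counting function $o(R^{1/2})$. The product over these eigenvalues,
\[
\Pi(\lambda)=\prod(1+\lambda^2/z_j)^n,
\]
is entire and $\Pi(0)=1$. It is bounded by $e^{o(|\lambda|)}$, as are the products with one factor omitted, uniformly.

Let $\lambda_1$ be a point far out on $A+1+\omega\R_+$. For $0<\vartheta\le\eta_1$, define a sector and a wedge by
\[
S(\vartheta)=\{\lambda:|\arg((\lambda-\lambda_1)/\omega)|\le\vartheta\},\qquad
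\cW(\vartheta)=\{\tau:|\arg(\omega\tau)|\le\pi/2-\vartheta\},
\]
each including its vertex. If $\chi$ is holomorphic in $S(\vartheta)$ and $|\chi|\le e^{o(|\lambda|)}$, then
\[
\cL\chi(\tau)=\int_{\lambda_1+\omega\R_+}e^{\lambda\tau}\chi(\lambda)\,d\lambda
\]
converges for $\dep\tau<0$. Rotating the half-line about $\lambda_1$ continues it holomorphically to $\C\setminus\cW(\vartheta)$.

Let $\chi_0$ be $\Pi$ times the left-hand side of \eqref{eq.trace}, and let $\delta'=\min\{\delta/4,\eta_1\}$. Then $\chi_0$ is holomorphic and bounded by $e^{o(|\lambda|)}$ in $S(\delta')$. Indeed, $\Pi$ cancels the poles coming from eigenvalues near the edge, and the other eigenvalues satisfy $|z_j+\lambda^2|\ge c_\delta(|z_j|+|\lambda|^2)$ there. For $\dep\tau<0$, \eqref{eq.trace} gives
\begin{equation}\label{eq.Borel}
\cL\chi_0(\tau)=\sum_{[\gamma]}\cL(\Pi B_\gamma)(\tau-\ell(\gamma))+\text{a function holomorphic for }\dep\tau<c_1 .
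\end{equation}
The series converges locally uniformly off the wedges $\ell(\gamma)+\cW(\eta_1)$. To see this for large $L(\gamma)$, rotate the half-line to the direction $\omega e^{-i\eta_1}$, and use \eqref{eq.B} together with
\[
\Re(\omega e^{-i\eta_1}\ell(\gamma))\ge cL(\gamma),\qquad |e^{-\lambda_1\ell(\gamma)}|\le e^{-AL(\gamma)/2}.
\]

We next find a length which is not hidden in the wedge of another. By Proposition \ref{prop.cone}, there are arbitrarily large lengths $\ell'$ with $\dep\ell'\le C_0\eps<c_1$. All lengths have nonnegative depth. Those in $\ell'-\cW(\eta_1)$ therefore lie within $c_1/\sin\eta_1$ of $\ell'$, and there are finitely many of them. Let $\ell_*$ be one of least depth among these. Then $\ell_*\notin\ell+\cW(\eta_1)$ for every length $\ell\ne\ell_*$. Also $\dep\ell_*<c_1$, and $\ell_*\notin\cW(\delta')$ if $\ell'$ is large enough. These three properties are shared by every point of the half-line $\ell_*-\bar\omega\R_+$.

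Let $B$ be the sum of the $B_\gamma$ over the classes with $\ell(\gamma)=\ell_*$, and put $\chi=\Pi B$. Continuing \eqref{eq.Borel} along this half-line shows that $\cL\chi$ extends holomorphically to a disc about $0$.

For $\lambda=\lambda_1+\mu\omega$ with $\mu>0$, and for any $a>0$, we have the inversion formula
\[
\chi(\lambda)=\frac1{2\pi i}\int_{\partial(\cW(\eta_1)-a\bar\omega)}e^{-\lambda\tau}\cL\chi(\tau)\,d\tau,
\]
with the appropriate orientation. Indeed, on each side of the contour $\cL\chi$ is an integral over one boundary ray of $S(\eta_1)$ and is $\BigO(|e^{\lambda_1\tau}|)$. Interchanging the integrals gives Cauchy's formula for $\chi(\lambda')e^{-a\bar\omega(\lambda'-\lambda)}$ in $S(\eta_1)$.

Take $a$ small, and replace the tip of the contour by a chord of positive depth inside the disc. The whole contour then lies in $\{\dep\tau\ge c\}$ for some $c>0$, and so $\chi(\lambda_1+\mu\omega)=\BigO(e^{-c\mu})$. Since $s\notin\cN$, the function $B$ has a nonzero limit by \eqref{eq.B}. Hence $\Pi$ decays exponentially along a half-line. An entire function of minimal exponential type with this property vanishes identically, by the Phragm\'en--Lindel\"of principle. This contradicts $\Pi(0)=1$.
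\end{proof}

\end{document}
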